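# An index theorem for arbitrary groups of quantized canonical transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Fredholm index of elliptic finite sums of Fourier integral operators whose canonical transformations lie in an arbitrary discrete group. The theorem holds on closed manifolds, and for Shubin operators on $\mathbb R^n$ combined with arbitrary metaplectic and Heisenberg–Weyl operators. Nothing is assumed about growth, invariant metrics or fixed point sets. Elements of infinite order contribute nothing, and each conjugacy class of finite order contributes an explicit characteristic number.

## 1. Introduction

Let a discrete group $\Gamma$ act by canonical transformations. Consider a finite sum $D=\sum_\gamma D_\gamma$, where $D_\gamma$ is a Fourier integral operator associated with $\gamma$. Savin, Schrohe and Sternin [SSS] developed the elliptic theory of these operators. The central problem is to compute their index, and it motivates the trace expansions and equivariant residues of [SS3]. The best previous results are the following.

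- For a single Fourier integral operator this is the Atiyah–Weinstein problem, solved by Epstein–Melrose [EM] and Leichtnam–Nest–Tsygan [LNT]. A version for families is in [DGMR].
- For groups of diffeomorphisms there are formulas for isometric actions of groups of polynomial growth [NSS]. Nonisometric actions were treated for $\mathbb Z$ [SSt] and for $\mathbb Z\times F$ with $F$ finite [AbS]. For general groups, the contribution of the identity is computed in [PR], and Perrot [P] gives residue formulas under nondegeneracy conditions on the fixed points.
- For general canonical transformations, Savin and Schrohe [SS1] identify the torsion contributions with algebraic indices of complete symbols. They show that the other contributions vanish for special groups, such as virtually abelian ones. An algebraic index theorem at the identity is proved in [GKN].
- On $\mathbb R^n$ there is a formula for subgroups of $\mathrm U(n)$ of polynomial growth [SS2].

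We prove a formula for all groups and all actions. The index is a finite sum of localized indices $\operatorname{ind}_{[g]}D$ over conjugacy classes. For $g$ of finite order, Section 2 defines a homology class $\operatorname{Ch}_g(u)$ of the principal symbol $u$ and a cohomology class $\operatorname{Td}_g$. Both live on the homotopy quotient of the fixed manifold of $g$ by its centralizer.

**Theorem A.** *Let $\Gamma$ be any countable group acting as in §2.1, and let $D$ be elliptic with symbol $u$.*

1. *If $g$ has infinite order, then $\operatorname{ind}_{[g]}D=0$.*
2. *If $g$ has finite order, then $\operatorname{Ch}_g(u)$ has finitely many nonzero components and $\operatorname{ind}_{[g]}D=\langle \operatorname{Td}_g,\operatorname{Ch}_g(u)\rangle$.*

*Consequently*
$$\operatorname{ind}D=\sum_{[g]\text{ of finite order}}\langle \operatorname{Td}_g,\operatorname{Ch}_g(u)\rangle .$$

The action need not lift to a representation by operators. As in [SS1, P], ellipticity means that the symbol has an inverse which is again a finite sum. Some earlier theorems allow, for their special groups, inverses in a completion or operators between ranges of projections. We do not treat those variants.

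The proof has three parts.

1. We define the symbol through the action on Gaussian wave packets. This absorbs the Maslov and metaplectic cocycles into an ordinary crossed product. The space involved is analogous to Connes' bundle of metrics [C2].
2. We show that in every cyclic homology group, the Chern character of $u$ is a finite combination of explicit test classes (§§3–5).
3. We compute the index of the test classes with the harmonic oscillator (§6). Testing on flat bundles follows the tradition of Mishchenko and Nistor [N].

The second part builds on an idea from OpenAI's proof of the Bass conjecture [O]: in high degree, cycles with connected supports are annihilated by invariant cocycles. To handle coefficients and torsion elements we need a stronger statement at the level of chains (Theorem 3.1). We prove it by a different method, using the random shifts of Miller–Peng–Xu [MPX] and the Lovász local lemma. No result of [O] is used.

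## 2. The terms of the formula

### 2.1. Operators

We treat two settings. Actions need not be faithful.

*Closed case.* $M$ is a closed Riemannian manifold, $H=L^2(M)$ and $\Sigma=T^*M\setminus0$. The group $\Gamma$ acts on $\Sigma$ by homogeneous canonical transformations. Let $I^m(\gamma)$ be the space of classical Fourier integral operators of order $m$ associated with the graph of $\gamma$.

*Shubin case.* $H=L^2(\mathbb R^n)$. The group $\Gamma$ acts on $\mathbb R^{2n}$ by affine symplectic maps, and on $\Sigma=\mathbb R^{2n}\setminus0$ by their linear parts. Put $I^m(\gamma)=\Psi^mU_\gamma$. Here $\Psi^m$ denotes the classical Shubin operators of order $m$, and $U_\gamma$ is a product of a Heisenberg–Weyl and a metaplectic operator which implements $\gamma$. Subgroups of $\mathbb C^n\rtimes\mathrm U(n)$ give the operators of [SS3].

In both cases put
$$X=\Sigma/\mathbb R_+,\qquad \mathcal A^m=\bigoplus_\gamma I^m(\gamma),\qquad A=\mathcal A^0/\mathcal A^{-1}=\bigoplus_\gamma A_\gamma .$$
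A square matrix $D$ over $\mathcal A^0$ is *elliptic* if its image $u$ over $A$ is invertible. It then has a parametrix $D'$ over $\mathcal A^0$ whose remainders have trace class components. Following [SS1], put
$$\operatorname{ind}_{[g]}D=\sum_{\gamma\in[g]}\operatorname{Tr}\,(DD'-D'D)_\gamma .$$
These numbers do not depend on $D'$, and their sum is $\operatorname{ind}D$.

### 2.2. The Gaussian symbol

A strictly positive Lagrangian $\Lambda\subset T_p\Sigma\otimes\mathbb C$ makes $T_p\Sigma$ a Hermitian space, through the identification
$$T_p\Sigma\cong W:=(T_p\Sigma\otimes\mathbb C)/\Lambda .$$
For $\Lambda=\{\xi=ix\}$, the complex coordinates are $x+i\xi$.

*Closed case.* Let $\mathcal J$ be the manifold of pairs $(p,\Lambda)$ for which the radial vector at $p$ has length one. It is a $\Gamma$-equivariant bundle over $X$ whose fibre is the Siegel half-space.

A point $j\in\mathcal J$ is the 2-jet at a point $y_0\in M$ of a function $\varphi$ with $\varphi(y_0)=0$, $d\varphi(y_0)=p$ and $\operatorname{Im}\varphi''(y_0)>0$. Take $\varphi$ quadratic in normal coordinates, multiply $e^{i\varphi/h}$ by a fixed cutoff, and normalize in $H$. Call the result $e_{j,h}$. For $F\in I^0(\gamma)$ there is a smooth function $\sigma(F)$ on $\mathcal J$ such that, locally uniformly in $j$,
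$$\|Fe_{j,h}-\sigma(F)(\gamma j)\,e_{\gamma j,h}\|\to0\qquad(h\to0).\tag{1}$$

This is the standard propagation of Gaussian wave packets; see [CF] and [H, Theorem 7.7.12]. Explicitly, in suitable coordinates $F$ has microlocally the form $f\mapsto(2\pi)^{-n}\int e^{iS(x,\eta)}a(x,\eta)\hat f(\eta)\,d\eta$. Expand at scale $\sqrt h$. The constant term of the phase vanishes by homogeneity, and a Gaussian integral gives (1). It shows that $\sigma(F)$ is the leading amplitude times $\det(1-\varphi''S_{\eta\eta})^{-1/2}$ times a positive normalizing factor.

*Shubin case.* Let $\mathcal S$ be the space of pairs consisting of a centre in $\mathbb R^{2n}$ and a strictly positive Lagrangian. Choose corresponding unit Gaussians $e_s$, smoothly in $s\in\mathcal S$. Then $U_\gamma e_s=m_\gamma(\gamma s)e_{\gamma s}$ with $|m_\gamma|=1$. Put $\mathcal J=X\times\mathcal S$ and $\sigma(PU_\gamma)(x,s)=p_0(x)m_\gamma(s)$, where $p_0$ is the principal symbol of $P$.

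In both cases $W$ is a $\Gamma$-equivariant Hermitian bundle on $\mathcal J$. We have two further properties.

**(G1)** The map $F\mapsto\sigma(F)\gamma$ induces a $*$-homomorphism $A\to C^\infty(\mathcal J)\rtimes\Gamma$. For each smooth section $j:X\to\mathcal J$, the map $a\mapsto\sigma(a)\circ j$ is an isomorphism $A_\gamma\to C^\infty(X)$.

The first assertion follows from the action on Gaussians. The second holds because $\sigma(F)$ is the usual principal symbol times a nowhere vanishing factor.

**(G2)** If $g$ has finite order, then $\mathcal J\to X$ has $g$-invariant sections, also in families, and $\mathcal J^g\to X^g$ is a bundle with contractible fibres.

For this, take barycentres in Siegel space and in affine space, and note that fixed sets are convex.

### 2.3. Cyclic homology

We use the conventions of [L]. Tensor powers of $A$ are direct sums of completed projective tensor products of the Fréchet spaces $A_\gamma$. Nonunital homomorphisms are handled by adjoining units. The periodicity operator is $S$, and
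$$\operatorname{ch}(u)=\sum_{k\ge0}(-1)^kk!\,\operatorname{tr}(u^{-1}\otimes u)^{\otimes(k+1)}\in HP_1(A).$$
The cyclic module $C(A)$ splits according to the conjugacy class of the product of the degrees. We write $\theta_{[g]}$ for the components of a class $\theta$.

Fix $g\in\Gamma$ with centralizer $Z$, and put
$$C=\langle g\rangle,\qquad N=Z/C,\qquad Y=C\backslash\Gamma .$$
Let $K_m$ be the sum of the spaces $A_{\gamma_0}\otimes\dots\otimes A_{\gamma_m}$, indexed by the tuples $(y;\gamma_0,\dots,\gamma_m)$ with $y=Cx\in Y$ and $\gamma_0\cdots\gamma_m=x^{-1}gx$. The *vertices* of this summand are $y_i=y\gamma_0\cdots\gamma_{i-1}$.

The usual formulas make $K$ a cyclic module, where $y$ is replaced by $y_m$ whenever the last factor moves to the front. The group $N$ permutes the summands freely, and the coinvariants are $K_N=C(A)_{[g]}$.

Let $E$ be the oriented chain complex, over $\mathbb C$, of the full simplex on $Y$. It is a projective resolution of $\mathbb C$ over $\mathbb CN$, and also over $\mathbb CZ$ if $g$ has finite order. The augmentation $E\otimes_NK\to C(A)_{[g]}$ is a quasi-isomorphism of mixed complexes.

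### 2.4. The characteristic classes

Let $g$ have finite order. Define an $N$-equivariant map of mixed complexes $\varepsilon:K\to(\Omega(\mathcal J^g),0,d)$ by
$$\varepsilon(Cx;a_0\otimes\dots\otimes a_m)=\frac1{m!}f_0\,df_1\cdots df_m\big|_{\mathcal J^g},\qquad f_i=\sigma(a_i)\circ(x\gamma_0\cdots\gamma_{i-1})^{-1}.$$
We also write $\varepsilon$ for the analogous Hochschild–Kostant–Rosenberg maps on other manifolds.

Let $\mathcal H_l$ be the homology of $E\otimes_N\Omega(\mathcal J^g)$, where $E_p\otimes\Omega^q$ has degree $l=p-q$. The augmentation and $1\otimes\varepsilon$ give a map
$$\operatorname{ch}_g:HP_1(A)\longrightarrow\prod_{l\text{ odd}}\mathcal H_l .$$

Let $X^g_d$ be the union of the components of $X^g$ of dimension $2d-1$. Orient it as the boundary at infinity of $\Sigma^g$, which carries the complex orientation given by $W$. By (G2) and Poincaré duality,
$$\mathcal H_l\cong\bigoplus_dH_{l+2d-1}(X^g_d\times_ZEZ;\mathbb C).\tag{2}$$
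To fix signs, we map both forms and smooth chains to currents, sending $\omega$ to $\int\omega\wedge(\cdot)$. We give chains and currents the differential $(-1)^k\partial$ in dimension $k$. Both maps are then equivariant quasi-isomorphisms.

Multiply the $(l,d)$ component of $\operatorname{ch}_g(\theta)$ by $(-1)^{d-1}(2\pi i)^{(l-1)/2}$. This defines
$$\operatorname{Ch}_g(\theta)\in\prod_kH_{2k}(X^g\times_ZEZ;\mathbb C),\qquad \operatorname{Ch}_g(u):=\operatorname{Ch}_g(\operatorname{ch}u).$$

Over $\mathcal J^g$, the bundle $W$ splits into the $Z$-equivariant eigenbundles $W_\zeta$ of $g$. Let $\lambda_{\zeta,i}$ be their Chern roots on $\mathcal J^g\times_ZEZ\simeq X^g\times_ZEZ$. Put
$$\operatorname{Td}_g=\prod_i\frac{\lambda_{1,i}}{e^{\lambda_{1,i}}-1}\ \prod_{\zeta\ne1}\prod_i\frac1{1-\zeta e^{\lambda_{\zeta,i}}}.$$
All terms in Theorem A are now defined.

For example, if $\Gamma$ acts by diffeomorphisms of $M$, the unitary shift operators have $\sigma=1$ and $W\cong T^*M\otimes\mathbb C$. The formula then involves only the usual symbol in $C^\infty(S^*M)\rtimes\Gamma$.

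## 3. A compression theorem

For a graph $Y$, let $P_\ell$ be the simplicial complex whose simplices are the sets of vertices contained in a walk of length at most $\ell$. Again $E$ denotes the chain complex of the full simplex on $Y$.

**Theorem 3.1.** *Given $\Delta$ and $\eta>0$, the following holds for all large $\ell$. If a group $N$ acts on a countable graph $Y$ of degree at most $\Delta$, there is an $N$-equivariant, augmentation-preserving chain map $f:C_*(P_\ell)\to E$ that vanishes in all degrees $\ge\eta\ell$.*

*Proof.* Put $k=\lceil\eta\ell\rceil$. We regard points of $|P_\ell|$ as probability measures $\mu$ on $Y$, and put $D_y(\mu)=\sum_x\mu(x)d(x,y)$. Let $(\xi_y)_{y\in Y}$ be independent exponential variables of a rate $\beta\ge1$ to be chosen. We will cover $|P_\ell|$ by the cells on which a given $y$ maximizes $\xi_y-D_y(\mu)$.

*Step 1: bad events.* For a simplex $F$, let $U_F=\{y:d(y,F)\le2\ell\}$. There are two kinds of bad events.

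- For a vertex $y$: the event $\xi_y>\ell$.
- For a simplex $F$: the event $\mathcal B_F$ that $\xi_y\le\ell$ on $U_F$ and that, for some $\mu\in|F|$, the maximum of $\xi_y-D_y(\mu)$ over $U_F$ is attained at least $k+1$ times.

Each event involves at most $(\Delta+1)^{3\ell}$ variables. Each variable occurs in at most $1+(\Delta+1)^{4\ell}2^{\ell+1}$ events. So there is an integer $c_0=c_0(\Delta)\ge2$ such that each event shares variables with at most $c_0^\ell$ events, itself included. Fix $\beta$ by $e^\beta=2c_0$. Events of the first kind have probability $(2c_0)^{-\ell}$.

*Step 2: the probability of $\mathcal B_F$.* Consider the polyhedron
$$\{(\mu,t)\in|F|\times\mathbb R:\ t\ge\xi_y-D_y(\mu)\text{ for all }y\in U_F\}.$$
On $\mathcal B_F$ it has a compact face, and hence a vertex $(\mu,t)$, at which at least $k+1$ of the displayed constraints are equalities. Since $\operatorname{diam}F\le\ell$, we have $|t|\le\ell$.

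Let $F'$ be the face of $F$ containing $\mu$ in its interior, and put $j=\dim F'$. Some set $I$ of $j+1$ of the equalities determines $(\mu,t)$ in $\operatorname{aff}(F')\times\mathbb R$. Almost surely there is no further equality, because the remaining variables are independent of this solution and have no atoms. Thus $j\ge k$.

Order the vertices $x_0,\dots,x_j$ of $F'$ so that $\sum_id(x_{i-1},x_i)\le\ell$. In barycentric coordinates $|F'|$ has volume $1/j!$. After column operations, the Jacobian matrix of $(\mu,t)\mapsto(t+D_y(\mu))_{y\in I}$ has rows
$$\big(1,\ d(x_1,y)-d(x_0,y),\ \dots,\ d(x_j,y)-d(x_{j-1},y)\big).$$
By Hadamard's inequality, its determinant has absolute value at most
$$(j+1)^{(j+1)/2}\prod_id(x_{i-1},x_i)\le J:=(j+1)^{(j+1)/2}\,2^\ell .$$

The density of $\xi_y$ at $s$ is at most $\beta\,\mathbb P(\xi_y>s)$. By change of variables, the probability that $(F',I)$ gives such a vertex is therefore at most
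$$J\beta^{j+1}\int_{|F'|\times[-\ell,\ell]}\ \prod_{y\in I}\mathbb P\big(\xi_y>t+D_y(\mu)\big)\prod_{y\in U_F\setminus I}\mathbb P\big(\xi_y\le t+D_y(\mu)\big)\,d\mu\,dt .$$
For different $I$ the integrands are probabilities of disjoint events, so their sum is at most one. Summing also over $F'$ gives
$$\mathbb P(\mathcal B_F)\le2^{\ell+1}\cdot2\ell\cdot2^\ell\beta^{\ell+1}\max_{k\le j\le\ell}\frac{(j+1)^{(j+1)/2}}{j!}\le c_1^\ell\,k^{-k/2},$$
with $c_1=c_1(\Delta)$. For large $\ell$ this is at most $(2c_0)^{-\ell}$.

*Step 3: an invariant law without bad events.* We use the Moser–Tardos theorem [MT] in the following form. Suppose finitely many events, determined by independent variables, have probability at most $p$. Suppose each shares variables with at most $d\ge1$ others, and $ep(d+1)\le1$. If one repeatedly resamples the variables of any event that currently holds, then each event is resampled at most once on average.

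Our events satisfy these bounds. Run the following process on all of $Y$. In each round, give the events fresh independent uniform priorities. Resample each event that holds and has the highest priority among the events sharing a variable with it.

Near a given event, any finite number of rounds depends only on a finite subsystem. There the process is an admissible run of the sequential algorithm. Hence each event is resampled at most once on average, and every variable stabilizes almost surely.

No bad event holds in the limit, since each event has the highest local priority infinitely often. The law of the limit $\xi$ is $N$-invariant.

*Step 4: the chain map.* Fix $\xi$ for which no bad event holds. Since $0\le\xi_y\le\ell$, all maximizers at points of $|F|$ lie in $U_F$. The cells therefore cover $|F|$ by finitely many compact convex sets, no $k+1$ of which meet. By the nerve theorem their nerve $\mathcal N_\xi(F)$ is contractible. It has dimension less than $k$, and it increases with $F$.

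Define $f_\xi(F)$ inductively as the chain of least $\ell^2$ norm in $\mathcal N_\xi(F)$ with boundary $f_\xi(\partial F)$. For vertices, require augmentation one instead. This is a chain map which vanishes in degrees $\ge k$, and the construction is equivariant in the pair $(\xi,F)$.

For fixed $F$, the chain $f_\xi(F)$ is measurable in $\xi$ and takes finitely many values. The expectation $f=\mathbb Ef_\xi$ under the law of Step 3 is the required map. ∎

## 4. Sparse cyclic classes

Let $A$ be a unital $\Gamma$-graded algebra. Call $\theta\in HP_*(A)$ *sparse* if there are a finite symmetric set $\Gamma_0\subset\Gamma$ and an integer $L$ with the following property. For each $m\ge1$, the image of $\theta$ in $HC_m(A)$ has a representative in the sum of the spaces $A_{\gamma_0}\otimes\dots\otimes A_{\gamma_i}$ with $\sum|\gamma_r|\le Lm$. Here $|\cdot|$ is the word length for $\Gamma_0$.

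Sparse classes form a vector space. Chern characters of invertible or idempotent matrices are sparse. Call a class *negligible* if its image in every $HC_m(A)$ is zero.

**Theorem B.** *Let $\theta$ be sparse.*

*(a) If $g$ has infinite order, then $\theta_{[g]}$ is negligible. This holds for the symbol algebra and, with algebraic tensor products, for every unital $\Gamma$-graded complex algebra.*

*(b) Let $A$ be the symbol algebra, let $\theta$ be odd, and let $g$ have finite order. Then $\operatorname{ch}_g(\theta)$ has finitely many nonzero components. If $\operatorname{ch}_g(\theta)=0$, then $\theta_{[g]}$ is negligible.*

Part (a) is a Bass conjecture with arbitrary coefficients. For $A=\mathbb C\Gamma$ and $m=0$ it recovers the theorem of [O].

Write $\mathbf K_s=K_s\oplus K_{s-2}\oplus\cdots$ for the complex computing the cyclic homology of $K$.

**Lemma 4.1.** *Let $m$ be large and $k=\lceil m/4\rceil$. The image of $\theta_{[g]}$ in $H_m(E\otimes_N\mathbf K)$ is represented by a cycle $z\in\bigoplus_{p<k}E_p\otimes_N\mathbf K_{m-p}$.*

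*Proof.* Make $Y$ a graph by joining $y$ to $y\gamma$ for $\gamma\in\Gamma_0$, and put $\ell=Lm$. The summands with $\sum|\gamma_r|\le\ell$ form a subcomplex $\mathbf K'\subset\mathbf K$. The vertex set of each such summand is a simplex $F$ of $P_\ell$, so $\mathbf K'=\bigoplus_F\mathbf K^F$.

The differential can only shrink $F$, and this enlarges the closed star $\operatorname{St}F$. Hence
$$\mathcal D=\bigoplus_FC_*(\operatorname{St}F)\otimes\mathbf K^F$$
is a subcomplex of $C_*(P_\ell)\otimes\mathbf K'$. Stars are contractible, and $N$ permutes the summands of $\mathbf K'$ freely. So the augmentation $\mathcal D_N\to\mathbf K'_N$ is a quasi-isomorphism.

Lift a representative of $\theta_{[g]}$ to $\mathcal D_N$ and apply $f\otimes1$, where $f$ is given by Theorem 3.1 with $\eta=1/(4L)$. The augmentation of the cycle is unchanged. ∎

*Proof of Theorem B.* Choose a representative $x_y\in\Gamma$ of each $y\in Y$. Let $\mathcal C$ be the linear category with objects $Y$ and
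$$\operatorname{Hom}(y',y)=\bigoplus_{y\gamma=y'}A_\gamma .$$
It is graded by the group $C$, the summand $A_\gamma$ having degree $x_y\gamma x_{y'}^{-1}$. Then $K$ is the part of total degree $g$ in the cyclic module of $\mathcal C$. On any finite set of objects, that cyclic module computes the homology of the corresponding unital algebra [L, 1.2.13].

(a) Here $C=\mathbb Z$, and the grading derivation acts as the identity on $K$. Goodwillie's theorem [L, 4.1.10] says that the action of a derivation, composed with $S$, is zero on cyclic homology. So $S=0$ on $H_*(\mathbf K)$.

Each $E_p$ is projective. It follows that $S$ sends a cycle with $E$-degrees $\le p$ to a cycle homologous to one with $E$-degrees $\le p-1$. Thus $S^kz$ is a boundary, and $\theta_{[g]}$ vanishes in $HC_{m-2k}(A)$. Since $m-2k\to\infty$, it is negligible.

(b) Choose a $C$-invariant section $j$ of $\mathcal J$. Send a morphism $a:y'\to y$ of degree $c$ to $(\sigma(a)\circ x_y^{-1}\circ j)\,c$. By (G1), this identifies every morphism space with $C^\infty(X)\rtimes C$, compatibly with products.

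The equivariant Hochschild–Kostant–Rosenberg theorem [BN] identifies the $g$-component of the Hochschild homology of $C^\infty(X)\rtimes C$ with $\Omega(X^g)$. By Morita invariance, $j^*\varepsilon:K\to\Omega(X^g)$ is therefore a quasi-isomorphism of mixed complexes.

Put $\delta=\dim\mathcal J$, and let $\boldsymbol\Omega_s=\bigoplus_{i\ge0}\Omega^{s-2i}(\mathcal J^g)$. The map $j^*$ is an isomorphism on de Rham cohomology. Hence $\varepsilon:\mathbf K\to\boldsymbol\Omega$ is an isomorphism on homology in degrees $>\delta$, and its cone has homology only in degrees $\le\delta+1$.

The complex $\boldsymbol\Omega$ splits by the weight $w=s-i$. For $w\ge\delta$, the summand of weight $w$ is the full de Rham complex, placed in degrees between $2w-\delta$ and $2w$. The component of $[\varepsilon z]$ of this weight is the component of $\operatorname{ch}_g(\theta)$ in $\mathcal H_{m-2w}$.

By Lemma 4.1, $\varepsilon z$ involves only weights with $2w\ge m-k$. Taking $w=\delta$, we see that the component in $\mathcal H_{m-2\delta}$ vanishes for all large odd $m$. Also $\mathcal H_l=0$ for $l<-\delta$. This proves finiteness.

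Suppose now that $\operatorname{ch}_g(\theta)=0$. Then $\varepsilon z$ bounds a chain whose weights satisfy $2w\ge m-k$. Such a chain has $E$-degrees at most $k'=k+\delta+1$. The cone of
$$E_{\le k'}\otimes_N\mathbf K\longrightarrow E_{\le k'}\otimes_N\boldsymbol\Omega$$
has homology only in degrees $\le k'+\delta+1$. For large $m$ this map is thus injective on $H_m$, and $z$ is a boundary. ∎

## 5. Test classes

### 5.1. The index cocycle and integration over parameters

Fix $p>\dim\Sigma$, so that operators of order $-1$ belong to the Schatten class $\mathcal L^p$. We have a graded extension with a continuous linear section,
$$0\to\mathcal L^p[\Gamma]\to\bigoplus_\gamma\big(I^0(\gamma)+\mathcal L^p\big)\to A\to0 .$$
Periodic cyclic homology and cohomology satisfy excision for such extensions [CQ, M]. The Chern character intertwines the index map with the boundary map $\partial$ [N].

Compose $\partial$ with the summation map $\mathcal L^p[\Gamma]\to\mathcal L^p$ and with the class in $HP^0(\mathcal L^p)$ extending the trace [C1]. This gives $\tau\in HP^1(A)$. Since $\partial$ respects conjugacy classes,
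$$\operatorname{ind}_{[g]}D=\tau\big(\operatorname{ch}(u)_{[g]}\big).\tag{3}$$
The class $\tau$ is represented in some finite degree, so it vanishes on negligible classes.

Let $B$ be a closed oriented manifold of even dimension, and put $C^\infty(B,A)=\bigoplus_\gamma C^\infty(B,A_\gamma)$. The cyclic Eilenberg–Zilber theorem [L, §4.3] identifies its cyclic complex, up to natural chain equivalence, with that of $C(C^\infty(B))\otimes C(A)$. Applying $\int_B\varepsilon$ to the first factor gives
$$\textstyle\int_B:HP_*(C^\infty(B,A))\to HP_*(A).$$
This map is built from the cyclic operators and lowers degrees by $\dim B$. It therefore preserves sparseness. It is natural on chains, so it commutes with $\partial$.

For $h\in\Gamma$ of finite order we also have
$$\textstyle\operatorname{ch}_h\circ\int_B=\int_B\circ\operatorname{ch}_h ,\tag{4}$$
where the right side uses the $\Gamma$-manifold $B\times\mathcal J$ and integration of forms. To see this, recall that $C(C^\infty(B))$ is continuously homotopy equivalent to $\Omega(B)$ [C1]. So every class is a finite sum of products $\alpha\times\theta$, with $\alpha$ a periodic cycle of $C^\infty(B)$. Multiplication by $\alpha$ is an equivariant chain map on the periodic complex of $K$, and
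$$\varepsilon(\alpha\times a)=\varepsilon(\alpha)\wedge\varepsilon(a).$$
Indeed, the shuffles give the right side, while the cyclic shuffles give multiples of $d\varepsilon(\alpha)\wedge d\varepsilon(a)=0$. This proves (4).

### 5.2. Construction

Let $g$ have finite order and let $B$ be connected. Take a principal $Z$-covering $\tilde B\to B$ and a smooth equivariant map $x:\tilde B\to X^g$. These data define a map $B\to X^g\times_ZEZ$, also denoted by $x$.

Put $X_B=(\tilde B\times X)/Z$, and define $\Sigma_B$ and $\mathcal J_B$ likewise. The group $C$ acts on the second factors. By (G2), choose a $C$-equivariant section $j:X_B\to\mathcal J_B$, which we view as a family of sections $j_{\tilde b}:X\to\mathcal J$. In the Shubin case, choose its $\mathcal S$-component independent of the point of $X$.

Put $s(\tilde b)=j_{\tilde b}(x(\tilde b))$. Then $s^*W$ descends to a Hermitian $C$-bundle $W_B$ over $B$. It has an invariant unit radial section $r$.

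Let $\kappa:X_B\to S(W_B)$ be a smooth equivariant fibrewise collapse map onto the unit sphere bundle. It sends $x$ to $r$, identifies a tubular neighbourhood of $x$ with the complement of $-r$, and sends the rest to $-r$. In the closed case, take its derivative along $x$ to be twice the natural identification $T_xX\cong r^\perp$. In the Shubin case, take the radial identification $X_B=S(W_B)$.

For $w\in W_B$, let $\operatorname{cl}(w)=w\wedge{}+(w\wedge{})^*$, acting from $\Lambda^{\rm ev}W_B$ to $\Lambda^{\rm odd}W_B$. Put
$$v=\operatorname{cl}(-r)^{-1}\operatorname{cl}(\kappa).$$
After adding the identity of a complementary bundle, $v$ is an equivariant function $X_B\to\mathrm{GL}(R)$ for a unitary representation $R$ of $C$. For each character $\nu$ of $C$, put
$$v_\nu=1+(v-1)\,\frac1{|C|}\sum_{c\in C}\nu(c)R(c)\,c .$$
This is an invertible matrix over $\mathfrak E=C^\infty(X_B)\rtimes C$. The cycle
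$$\theta_B=\sum_\nu\nu(g)^{-1}\operatorname{ch}(v_\nu)$$
is $|C|$ times the part of $\operatorname{ch}(v_1)$ of total degree $g$.

Choose finitely many local sections $\tilde b_i$ of $\tilde B\to B$, related by $\tilde b_i=z_{ik}\tilde b_k$, and subordinate real functions with $\sum\chi_i^2=1$. For $f\in C^\infty(X_B)$ and $c\in C$, define $\rho(fc)_{ik}(b)\in A_{cz_{ik}}$ by
$$\sigma\big(\rho(fc)_{ik}(b)\big)\circ j_{\tilde b_i}=\chi_i(b)\chi_k(b)\,f(\tilde b_i,\cdot).$$
By (G1) and the equivariance of $j$, this is a homomorphism from $\mathfrak E$ to matrices over $C^\infty(B,A)$. The *test class* is
$$t_B=(2\pi i)^{-\dim B/2}\int_B\rho_*\theta_B\in HP_1(A).$$
It is sparse, because only finitely many elements $cz_{ik}$ occur.

### 5.3. Its Chern character

**Proposition 5.1.** *We have $\operatorname{Ch}_g(t_B)=x_*\big(x^*\operatorname{Td}_g^{-1}\cap[B]\big)$. If $h\notin[g]$ has finite order, then $\operatorname{ch}_h(t_B)=0$.*

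*Proof.* By (4), we first compute $\operatorname{ch}_h(\rho_*\theta_B)$. Chains of $C^\infty(B,A)$ are functions on powers of $B$. Passing to germs along the diagonal gives a quotient of the corresponding module $K$. This quotient is again free, and $\varepsilon$ factors through it. So we may compute with germs.

Near the diagonal, $z_{i_0i_1}\cdots z_{i_mi_0}=1$. The germ of $\rho_*\theta_B$ therefore has total degree $g$. This proves the second assertion.

The germs of chains of $\mathfrak E$ of total degree $g$ form a complex of fine sheaves on $B$. Let $\mathcal G$ be the complex of compactly supported sections of its pullback to $\tilde B$. By partitions of unity, $\mathcal G$ consists of projective $\mathbb CZ$-modules, and $\mathcal G_Z$ is the complex of germs on $B$. The same holds for the complex $\Omega_c(\tilde B\times\mathcal J^g)$ of forms with compact support in $\tilde B$, whose coinvariants are $\Omega(\mathcal J_B^g)$.

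We lift $\rho_*$ to an equivariant map from $\mathcal G$ to the germ quotient of $K$. At a point $\tilde b=z_i\tilde b_i$, give the term with matrix indices $(i_0,\dots,i_m)$ the initial vertex $Cz_{i_0}$, and then sum over the sheets. This respects the cyclic operators because $z_iz_{ik}=z_k$.

Applying $\varepsilon$ before summing over the sheets gives an equivariant map $\varepsilon':\mathcal G\to\Omega_c(\tilde B\times\mathcal J^g)$. Consequently $\operatorname{ch}_g\big(\int_B\rho_*\theta_B\big)$ is the image of $[\varepsilon'\theta_B]$ under
$$H^*(\mathcal J^g_B)=H_*\big(E\otimes_Z\Omega_c(\tilde B\times\mathcal J^g)\big)\xrightarrow{\ \int_{\tilde B}\ }\mathcal H_* .$$
In terms of currents and (2), this map is Poincaré duality on $X_B^g$ followed by pushforward to $X^g\times_ZEZ$.

Along the section $j$, the homomorphism $\rho$ replaces $f$ by the matrix $(\chi_i\chi_kf)$. The cutoffs drop out of the trace, since $\sum\chi_i^2=1$, $\sum\chi_i\,d\chi_i=0$ and $\sum d\chi_i\wedge d\chi_i=0$. Hence, on $X_B^g$,
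$$j^*\varepsilon'\theta_B=\varepsilon\theta_B=\sum_k\frac{k!}{(2k+1)!}\operatorname{tr}\big(R(g)(v^{-1}dv)^{2k+1}\big).$$
After dividing the $k$-th term by $(2\pi i)^{k+1}$, this is the topological equivariant Chern character of $v$ at $g$.

Since $v=1$ outside the tubular neighbourhood, this class is the Thom class of the section $x$ times its own fibre integral. The coboundary of $\operatorname{cl}(-r)^{-1}\operatorname{cl}(w)$ in $K_C(W_B)$ is, up to a universal sign, the Koszul class. The Chern character of the Koszul class has fibre integral
$$\prod_i\frac{1-e^{\lambda_{1,i}}}{\lambda_{1,i}}\prod_{\zeta\neq1}\prod_i(1-\zeta e^{\lambda_{\zeta,i}})=(-1)^d\,x^*\operatorname{Td}_g^{-1}$$
by [AtS, §§2–3], where $d$ is the rank of $W_1$. The case $d=1$, in which $\oint dw/w=2\pi i$, fixes the universal sign. So the fibre integral of $\varepsilon\theta_B$ is
$$(-1)^{d-1}\sum_k(2\pi i)^{d+k}\,(x^*\operatorname{Td}_g^{-1})_{2k}.$$
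The $k$-th term contributes to $\mathcal H_l$ with $l=\dim B-2k-2d+1$. The constants in the definitions of $\operatorname{Ch}_g$ and $t_B$ cancel its sign and its power of $2\pi i$. ∎

## 6. The index of a test class

**Proposition 6.1.** *The family of symbols $1+\rho(v_\nu-1)$ has as its index bundle the trivial line if $\nu=1$, and zero otherwise. Hence $\tau(t_B)=\int_B1$.*

The second statement follows from the first, because $\partial$ commutes with the Chern character and with $\int_B$.

Choose operators $F_{ik,c}\in I^0(cz_{ik})$, smooth in $b$, with $\sigma(F_{ik,c})\circ j_{\tilde b_i}=1$. On $H\otimes R$ put
$$\Pi_{ik}=\frac1{|C|}\sum_c\nu(c)R(c)F_{ik,c}.$$
By (G1), we have $\Pi_{ik}\Pi_{kl}=\Pi_{il}$ and $\Pi_{ik}^*=\Pi_{ki}$ modulo $\mathcal A^{-1}$. If $Q_i$ is a pseudodifferential operator with principal symbol $v(\tilde b_i,\cdot)$, then
$$D(b)=1+\big(\chi_i\chi_k(Q_i-1)\Pi_{ik}\big)_{i,k}$$
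has the required symbol.

For a given $b$, pick an index, called $0$, with $\chi_0(b)\ne0$. Let $V$ be the column $(\chi_i\Pi_{i0})_i$. Then
$$V^*V=\Pi_{00},\qquad VV^*V=V\qquad\text{modulo }\mathcal A^{-1}.\tag{5}$$

### 6.1. The Shubin case

Let $e_i$ be the Gaussian belonging to $s(\tilde b_i)$, and let $w_i$ be its centre. Take for $F_{ik,c}$ the multiple of $U_{cz_{ik}}$ that sends $e_k$ to $e_i$. All the identities above are then exact.

Let $T_i$ be the Weyl quantization of $w\mapsto\operatorname{cl}(w-w_i)$. In unitary coordinates it is the even-to-odd part of $\sum_l(a_l\epsilon_l+a_l^*\epsilon_l^*)$. Here the $a_l$ are annihilation operators and the $\epsilon_l$ are exterior multiplications. With Planck constant $h$, which is $1$ for now,
$$\Big(\sum_la_l\epsilon_l+a_l^*\epsilon_l^*\Big)^2=\sum_la_l^*a_l+2h\deg .\tag{6}$$
So $T_i$ is surjective, and its kernel is spanned by $e_i\otimes1$.

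Take $Q_i=\operatorname{cl}(-r)^{-1}T_i(1+T_i^*T_i)^{-1/2}$, extended by the identity to $H\otimes R$. The covariance of Weyl quantization gives $Q_i\Pi_{ik}=\Pi_{ik}Q_k$. Therefore
$$D(b)=(1-VV^*)+VQ_0V^* .$$
This operator is surjective. Its kernel is zero for $\nu\neq1$. For $\nu=1$ it is spanned by the global section $(\chi_ie_i\otimes1)_i$.

### 6.2. The closed case

Let $p_0$ be the section of $\Sigma_B$ underlying $s$. Choose a positive $C$-invariant function $|p|$ on $\Sigma_B$, homogeneous of degree one, with $|p_0|=1$ and with level set orthogonal to $r$ at $p_0$.

Choose a smooth nondecreasing function $\phi$ that is $0$ near $0$ and $1$ near $\infty$, with $\phi(1)=\phi'(1)=\frac12$. Put
$$\psi=\phi(|p|)\,\kappa-\big(1-\phi(|p|)\big)\,r,\qquad q=\operatorname{cl}(-r)^{-1}\operatorname{cl}(\psi),$$
and extend $q$ by the identity to $R$. The map $\psi$ vanishes only at $p_0$, where its fibre derivative is the identity of $W_B$. So $q$ is equivariant and invertible away from $p_0$. It equals $1$ near the zero section and $v$ near infinity.

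Take $Q_i=1+\operatorname{Op}_h(q(\tilde b_i,\cdot)-1)$. For each $h>0$ this has classical principal symbol $v(\tilde b_i,\cdot)$. We let $h\to0$. All estimates below are in norm and are uniform in $b$.

**Lemma 6.2.** *There are $c>0$ and unit vectors $e=e_{s(\tilde b_0),h}\otimes1+o(1)$ such that $Q=Q_0$ satisfies*
$$\|Qe\|=O(h),\qquad\|Q^*f\|\ge c\sqrt h\,\|f\|,\qquad\|Qf\|+\sqrt h\,|\langle f,e\rangle|\ge c\sqrt h\,\|f\|.\tag{7}$$

*Proof.* We may ignore the summand on which $q=1$. Use cotangent coordinates $z$ centred at $p_0$. Let $Q'$ be the quantization on $\mathbb R^n$ of the linearization of $q$. By (6), $Q'$ satisfies (7), with $e$ its Gaussian ground state. Also
$$\|\operatorname{Op}_h(z_l)f\|\lesssim\|Q'f\|+\sqrt h\,\|f\|,$$
and likewise for the adjoint.

On a small neighbourhood of $p_0$, the symbol $q$ differs from its linearization by $\sum r_lz_l$. Here the $r_l$ vanish at $p_0$, and can be taken compactly supported with arbitrarily small supremum. Hence $Q''=Q'+\sum\operatorname{Op}_h(r_l)\operatorname{Op}_h(z_l)$ satisfies the two lower bounds for small $h$. Moreover $Q''e=O(h)$, since the perturbation vanishes to second order at $p_0$.

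Let $\Theta$ be a scalar microlocal cutoff to this neighbourhood, equal to $1$ near $p_0$. Then $(Q-Q'')\Theta$, $[Q,\Theta]$, $(1-\Theta)e$ and $(1-\Theta^*)e$ are all $O(h)$. Ellipticity away from $p_0$ gives $\|(1-\Theta)f\|\lesssim\|Qf\|+h\|f\|$. The same holds for $Q^*$.

Apply the bounds for $Q''$ to $\Theta f$ and absorb the terms $O(h)\|f\|$. This gives (7). Finally, Gaussians with the same 2-jet of the phase agree up to $O(\sqrt h)$. ∎

Let $f$ be a symbol that vanishes near the zero section and is homogeneous of degree zero near infinity. Then $h^{-1}f(x,h\xi)$ is bounded in $S^1$. So products of $\operatorname{Op}_h(f)$ with operators of order $-1$ are $O(h)$, and Egorov's theorem holds with error $O(h)$. It follows that
$$D(b)=1+V(Q-1)V^*+O(h),\qquad[V^*V,Q]=O(h).$$

Let $V_1$ be the partial isometry obtained from $V$ by replacing singular values above $1/\sqrt2$ by $1$ and the others by $0$. There are bounded Borel functions $k_1,k_2$ such that
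$$V_1-V=k_1(VV^*)(VV^*V-V),\qquad V_1^*V_1-V^*V=k_2(V^*V)\big((V^*V)^2-V^*V\big).$$
In the second product the factors commute. By (5) we obtain
$$D(b)=(1-V_1V_1^*)+V_1QV_1^*+O(h),\qquad[V_1^*V_1,Q]=O(h).$$
Thus $D(b)$ inherits the three estimates (7), with $e$ replaced by $V_1e$. By (1),
$$V_1e=\delta_{\nu,1}\,\big(\chi_i\,e_{s(\tilde b_i),h}\otimes1\big)_i+o(1).\tag{8}$$

Fix a small $h$. Each $D(b)$ is surjective, with a right inverse of norm $O(h^{-1/2})$. If $\nu\neq1$, the last estimate in (7) shows that $D(b)$ is injective.

If $\nu=1$, that estimate shows that the kernel has dimension at most one. Since $D(b)V_1e=O(h)$, the vector $V_1e$ lies within $O(\sqrt h)$ of the kernel. The kernels therefore form a line bundle. Projecting the continuous family on the right of (8) onto it gives a nowhere vanishing section. This proves Proposition 6.1. ∎

## 7. Proof of Theorem A

The class $\operatorname{ch}(u)$ is sparse. If $g$ has infinite order, then Theorem B(a) and (3) give $\operatorname{ind}_{[g]}D=0$.

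Let $g$ have finite order. By Theorem B(b), $\operatorname{Ch}_g(u)$ has finitely many nonzero components.

By Thom's theorem, the even homology of $X^g\times_ZEZ$ is spanned over $\mathbb C$ by classes $x_*[B]$ as in §5.2. The constant term of $\operatorname{Td}_g^{-1}$ is nonzero. By Proposition 5.1 and induction on the degree, the classes $\operatorname{Ch}_g(t_B)$ also span. Choose a finite linear combination $t$ of test classes with
$$\operatorname{Ch}_g(t)=\operatorname{Ch}_g(u).$$

By Theorem B(b), the class $(\operatorname{ch}(u)-t)_{[g]}$ is negligible. By Theorem B and Proposition 5.1, all components of $t$ other than $t_{[g]}$ are negligible. Hence (3) gives $\operatorname{ind}_{[g]}D=\tau(t)$.

For each test class, Propositions 6.1 and 5.1 give
$$\tau(t_B)=\int_B1=\langle\operatorname{Td}_g,\operatorname{Ch}_g(t_B)\rangle .$$
By linearity, $\operatorname{ind}_{[g]}D=\langle\operatorname{Td}_g,\operatorname{Ch}_g(u)\rangle$. ∎
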